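\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bA}{\mathbb A}\newcommand{\bF}{\mathbb F}\newcommand{\bQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}\newcommand{\ph}{\varphi}\newcommand{\ep}{\varepsilon}
\newcommand{\PT}{\mathbf T}\newcommand{\XX}{\mathbf X}\newcommand{\YY}{\mathbf Y}
\newcommand{\ZZ}{\mathbf Z}\newcommand{\WW}{\mathbf W}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Fr}{Fr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmABC}{Theorem}\renewcommand{\thethmABC}{\Alph{thmABC}}
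\newtheorem*{exI}{Example}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[Congruence subgroups and cubical Ramanujan complexes]{The congruence subgroup property for quaternionic lattices on products of trees, and the expansion of cubical Ramanujan complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- We prove Serre's congruence subgroup conjecture for the lattices that quaternion division algebras over global fields define in products of $d\ge2$ trees. Consequently every finite cover of the quaternionic cube complexes of Rungtanapirom, Stix and Vdovina is Ramanujan.

We disprove their conjecture that infinitely many of the congruence covers are coboundary expanders. For $d\ge 3$ no finite cover is one, but the $2$-skeleta of an explicit tower of covers are.
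\end{quotation}

\setcounter{tocdepth}{1}{\scriptsize\tableofcontents}

\section{Introduction}

An irreducible lattice in a product of trees can be a simple group \cite{BM}. The lattices that come from quaternion algebras are instead residually finite, and Serre's congruence subgroup conjecture \cite{Se} predicts all their finite quotients. Serre proved it for $\SL_2$. For quaternion division algebras it has remained open, see the account in \cite{Ra}. The known results require inverting infinitely many primes: almost all primes, or almost all in an arithmetic progression \cite{PR,RR}, or, over number fields, a set of positive density \cite{Ra}.

Rungtanapirom, Stix and Vdovina \cite{RSV} gave explicit quaternionic lattices $\Gamma_S$ acting simply transitively on the vertices of a product of $d$ trees, over $\bF_q(t)$ and over $\bQ$. Over $\bF_q(t)$, with $q$ odd, they proved that the quotient $X_\Gamma$ by a \emph{congruence} subgroup $\Gamma\subseteq\Gamma_S$ is a cubical Ramanujan complex \cite[Theorem 6.12]{RSV}. They conjectured that infinitely many of these are coboundary expanders \cite[Conjecture 6.13]{RSV}.

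\smallskip

We remove the congruence hypothesis by showing that two places suffice for Serre's conjecture.

\begin{thmABC}[Theorem \ref{thm:csp}]
Let $K$ be a global function field or a totally real number field, and let $D/K$ be a quaternion division algebra that splits at no more than one archimedean place. Let $\Sigma$ be a finite set of at least two places at which $D$ splits, containing the split archimedean place if there is one. Then every $\Sigma$-arithmetic subgroup of $\SL_{1,D}(K)$ is a congruence subgroup.
\end{thmABC}

The level may involve the ramified finite places. Besides all lattices of \cite{RSV} with $d\geq 2$, the theorem covers Ihara's cocompact lattices in $\SL_2(\mathbb R)\times\SL_2(\bQ_p)$.

\begin{thmABC}[Theorem \ref{thm:ram}]
Let $\Gamma_S$ be one of the quaternionic lattices of \cite{RSV}, in any characteristic, with $d\ge2$. Then $X_\Gamma$ is a cubical Ramanujan complex for every torsion-free subgroup $\Gamma\subseteq\Gamma_S$ of finite index.
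\end{thmABC}

This fails for $d=1$. Theorem A also controls the cohomology on which the conjecture depends.

\begin{thmABC}[Theorem \ref{thm:cob}]
Let $\Gamma_S$ be the lattice of \cite{RSV} over $\bF_q(t)$, with $q$ odd and $d\geq2$. We use coefficients $\bF_2$.
\begin{enumerate}
\item None of the complexes of \cite[Theorem 6.12]{RSV} is a coboundary expander.
\item If $d\ge3$, no subgroup $\Gamma\subseteq\Gamma_S$ of finite index yields a coboundary expander $X_\Gamma$.
\item If $d\ge3$, the $2$-skeleta of the $X_{\Gamma(n)}$ are coboundary expanders of bounded degree, where $\Gamma(n)$ is the principal congruence subgroup of level $\fm_0^n\fm_\infty$ at the two ramified places.
\end{enumerate}
\end{thmABC}

\begin{exI}
The lattice $\Gamma_{\{2,3,4\}}$ of \cite{RSV} acts on a product of three $6$-regular trees. In every finite cover of its $1$-vertex cube complex, each eigenvalue of a directional adjacency operator is $\pm6$ or has absolute value at most $2\sqrt5$. The $2$-skeleta of the $X_{\Gamma(n)}$ are coboundary expanders built on Cayley graphs of valency $18$.
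\end{exI}

Assertion (1) has an elementary cause: the levels in \cite{RSV} avoid the ramified places. Assertion (2) shows that for $d\geq3$ no change of level repairs the conjecture. For (3) we prove that the $(d-1)$-skeleta are cosystolic expanders, whatever the valencies (Corollary \ref{cor:cos}). The local-to-global arguments for simplicial complexes \cite{KKL,EK} and for cube complexes \cite{DLV,GJ,BLN} need a strong spectral gap, hence large valencies. Coboundary expanders of bounded degree are known from other constructions \cite{CL,OAI}. The passage from Serre's conjecture to coboundary expansion goes back to \cite[\S8]{KKL}.

Two things are not done here. We do not decide whether the complexes $X_{\Gamma(n)}$ are coboundary expanders when $d=2$, see Remark \ref{rmk:open}. And Theorem A says nothing about fields with complex places or algebras with several split real places.

\smallskip

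The proof of Theorem A occupies Sections \S\ref{sec:lattices}--\ref{sec:curves}. One place $u\in\Sigma$ uniformizes a modular curve. A second place $v\in\Sigma$ provides a Hecke correspondence, and a finite quotient of the lattice is an \'etale cover of this correspondence. We reduce modulo a third place $w$, where the curve with Iwahori level has two components that meet in the supersingular points. Gluing covers along these points and lifting them is Ihara's method \cite{Ih}. Our new step is to apply to the \emph{unknown cover} a theorem of Krishnamoorthy \cite{Kr}, which generalizes one of Hallouin and Perret \cite{HP}: an \'etale correspondence without a core has at most one finite orbit. This makes the gluing automatic, so the finite quotient survives inverting $w$. Doing this for almost all $w$ brings us to the case treated by Prasad and Rapinchuk \cite{PR}.

Section \S\ref{sec:ram} deduces Theorem B, and Section \S\ref{sec:cob} treats expansion.

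\section{Lattices of quaternions and their finite quotients}\label{sec:lattices}

\subsection{Congruence subgroups}
Throughout, $K$ and $D$ are as in Theorem A, and $G=\SL_{1,D}$. A place is \textbf{split} if $D$ splits there. A finite non-empty set of split places is \textbf{admissible} if it contains the split archimedean place, when there is one.

\begin{nota}
For admissible $\Sigma$, let $\bA^\Sigma$ be the ring of finite ad\`eles without the components in $\Sigma$. The \textbf{congruence subgroups} are the groups
\[
\Delta_\Sigma(U)=G(K)\cap U,\qquad U\subseteq G(\bA^\Sigma)\text{ compact open}.
\]
A subgroup of $G(K)$ is $\Sigma$-arithmetic if it is commensurable with them. We write products of groups at disjoint sets of places by juxtaposition.

For a finite split place $x$, let $q_x$ be its norm and $T_x$ the Bruhat--Tits tree of $G(K_x)\simeq\SL_2(K_x)$. We fix an edge of $T_x$. Its end points have stabilizers $P_{x,0}$ and $P_{x,1}$, and we set $P_{x,e}=P_{x,0}\cap P_{x,1}$.
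\end{nota}

By strong approximation, $G(K)$ is dense in $G(\bA^\Sigma)$. In particular, an arithmetic subgroup that contains a congruence subgroup is itself one. Moreover, for a finite split place $x\notin\Sigma$ and $H\subseteq G(\bA^{\Sigma\cup x})$ compact open, $\Delta_{\Sigma\cup x}(H)$ is dense in $G(K_x)$. Its action on $T_x$ therefore gives
\begin{equation}\label{eq:amalgam}
\Delta_{\Sigma\cup x}(H)=\Delta_\Sigma(HP_{x,0})\ast_{\Delta_\Sigma(HP_{x,e})}\Delta_\Sigma(HP_{x,1}).
\end{equation}
We will also use that $\SL_2(K_x)$ has no proper subgroup of finite index.

\subsection{Inverting further primes}

\begin{lem}\label{lem:ext}
Let $\Pi$ be a finite set of finite split places outside the admissible set $\Sigma$. Let $H\subseteq G(\bA^{\Sigma\cup\Pi})$ and $W\subseteq\prod_{x\in\Pi}G(K_x)$ be compact open. Set $\Delta=\Delta_\Sigma(HW)$ and $\tilde\Delta=\Delta_{\Sigma\cup\Pi}(H)$, and let $Q$ be a finite group.
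\begin{enumerate}
\item We have $\tilde\Delta=N\Delta$ for every subgroup $N\subseteq\tilde\Delta$ of finite index. A homomorphism $\tilde\Delta\to Q$ is determined by its restriction to $\Delta$.
\item Let $\ph:\Delta\to Q$ be a homomorphism and $H'\subseteq H$ an open subgroup. If the restriction of $\ph$ to $\Delta_\Sigma(H'W)$ extends to $\Delta_{\Sigma\cup\Pi}(H')$, then $\ph$ extends to $\tilde\Delta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The closure of $N$ in $\prod_{x\in\Pi}G(K_x)$ has finite index, so it is everything. Hence $\tilde\Delta\subseteq NW$, and the first claim follows. For the second, let $N$ be the intersection of the kernels of two homomorphisms.

(2) We may assume that $H'$ is normal in $H$. Let $\psi$ be the given extension to $N=\Delta_{\Sigma\cup\Pi}(H')$. For $\gamma\in\Delta$ the identity
\[
\psi(\gamma n\gamma^{-1})=\ph(\gamma)\psi(n)\ph(\gamma)^{-1}
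\]
holds for $n\in N\cap\Delta=\Delta_\Sigma(H'W)$, hence for all $n\in N$ by (1). So $n\gamma\mapsto\psi(n)\ph(\gamma)$ is a well-defined homomorphism on $N\Delta=\tilde\Delta$.
\end{proof}

The next result is proved in \cite{PR} over all global fields under the Margulis--Platonov conjecture, which is a theorem for $\SL_{1,D}$, see \cite{RSS}.

\begin{thm}[Prasad--Rapinchuk]\label{thm:PR}
Let $F$ be a finite set of finite places containing those at which $D$ ramifies, and let $U_F\subseteq\prod_{x\in F}G(K_x)$ be compact open. Then every subgroup of finite index in $G(K)\cap U_F$ contains $G(K)\cap U'_F$ for some open subgroup $U'_F\subseteq U_F$.
\end{thm}

For $U=\prod_xU_x$ we write $U^\Pi$ for the product over $x\notin\Pi$. We choose the edges so that $U_w=P_{w,0}$ for almost all $w$.

\begin{prop}\label{prop:criterion}
Let $\ph:\Delta_\Sigma(U)\to Q$ be a homomorphism to a finite group. Suppose that for almost all $w$ it extends to a homomorphism $\ph_w:\Delta_{\Sigma\cup w}(U^w)\to Q$. Then $\ker(\ph)$ is a congruence subgroup.
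\end{prop}
\begin{proof}
Let $\Pi_\infty$ be the set of finite split places $w\notin\Sigma$ for which $U_w=P_{w,0}$ and $\ph_w$ exists. We show by induction that for each finite $\Pi\subseteq\Pi_\infty$ the map $\ph$ has an extension $\ph_\Pi$ to $\Delta_{\Sigma\cup\Pi}(U^\Pi)$.

Let $w\in\Pi_\infty\setminus\Pi$, and set $H=U^{\Pi\cup w}$ and $W=\prod_{x\in\Pi}U_x$. Consider the restriction of $\ph_w$ to $\Delta_\Sigma(HP_{w,1}W)$. On $\Delta_\Sigma(HP_{w,e}W)$ it equals $\ph$, so there it is extended to $\Delta_{\Sigma\cup\Pi}(HP_{w,e})$ by $\ph_\Pi$. By Lemma \ref{lem:ext} it extends to $\Delta_{\Sigma\cup\Pi}(HP_{w,1})$, and this extension agrees with $\ph_\Pi$ on $\Delta_{\Sigma\cup\Pi}(HP_{w,e})$. Now \eqref{eq:amalgam} yields $\ph_{\Pi\cup w}$.

The $\ph_\Pi$ are compatible by Lemma \ref{lem:ext}(1). They define an extension of $\ph$ to $G(K)\cap\prod_{x\in F}U_x$, where $F$ is the finite set of finite places outside $\Sigma\cup\Pi_\infty$. We apply Theorem \ref{thm:PR} to its kernel.
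\end{proof}

\section{Correspondences of curves}\label{sec:corr}

\subsection{Covers and clumps}

\begin{defi}
A \textbf{correspondence} is a diagram $\XX=(X^0\leftarrow X^e\to X^1)$ of schemes whose arrows are finite \'etale and surjective. A \textbf{cover} $\WW\to\XX$ is a morphism of such diagrams given by three finite \'etale maps, with both squares cartesian. Torsors under a finite group are defined in the same way.

An \textbf{invariant subset} of $\WW$ is a triple of subsets $A^i\subseteq W^i$ such that $A^e$ is the preimage of both $A^0$ and $A^1$. The \textbf{pieces} of $\WW$ are its minimal non-empty open and closed invariant subsets. A \textbf{clump} is a non-empty finite invariant set of closed points.

A correspondence of connected smooth projective curves over a field $k$ has \textbf{no core} if $k(X^0)\cap k(X^1)=k$ inside $k(X^e)$.
\end{defi}

If the terms of $\XX$ are connected curves, a cover is the disjoint union of its pieces, and each piece is a cover of constant positive degree.

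For the rest of this section $k$ is an algebraic closure of a finite field. The following lemma is a form of \cite[Theorem 9.6]{Kr}. We give the proof, since our curves may be disconnected.

\begin{lem}\label{lem:clump}
Let $\XX$ be a correspondence of connected smooth projective curves over $k$ with no core, and let $\WW$ be a piece of a cover of $\XX$. Then any two clumps of $\WW$ meet.
\end{lem}
\begin{proof}
Suppose that $A$ and $B$ are disjoint clumps, and view them as reduced divisors. Since the arrows are \'etale, $A^e$ is the pullback of both $A^0$ and $A^1$, and likewise for $B$.

The connected components that meet $A$ form an invariant subset. So all components meet $A$, and also $B$. The ratio of the degrees of $A$ and $B$ is the same on a component of $W^e$ as on its images in $W^0$ and $W^1$. Hence it is the same on all components, and there are $a,b>0$ such that $aA-bB$ has degree $0$ on each component.

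The $k$-points of a Jacobian form a torsion group. After multiplying $a$ and $b$ by an integer, we may thus write $aA^i-bB^i=\operatorname{div}(f^i)$ for $i=0,1$. On $W^e$ the quotient $f^0/f^1$ is locally constant. Its values are roots of unity, so after passing to powers we have $f^0=f^1$ on $W^e$.

As the squares are cartesian, the characteristic polynomials of $f^0$ over $k(X^0)$ and of $f^1$ over $k(X^1)$ agree over $k(X^e)$. Their coefficients therefore lie in $k$. So $f^0$ is locally constant, although its divisor is not zero.
\end{proof}

\subsection{Restriction to a component}

\begin{prop}\label{prop:lefschetz}
Let $\ZZ$ be a correspondence of connected projective curves over $k$. Suppose that it is the union of two closed invariant subsets $\ZZ_0$ and $\ZZ_1$ whose terms are irreducible curves, with the reduced structure. Suppose that there is a morphism $\ZZ_0\to\XX$ consisting of universal homeomorphisms, with $\XX$ as in Lemma \ref{lem:clump}.

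Then every isomorphism between the restrictions to $\ZZ_1$ of two $Q$-torsors on $\ZZ$, for a finite group $Q$, extends to $\ZZ$.
\end{prop}
\begin{proof}
Universal homeomorphisms induce equivalences on finite \'etale covers \cite[IX 4.10]{SGA1}. So there is nothing to prove if $\ZZ_0=\ZZ_1$. Otherwise $\ZZ_0\cap\ZZ_1$ is finite, and it is non-empty by connectedness. Let $\WW\to\ZZ$ be the cover of isomorphisms between the two torsors, and let $\WW_j$ be its restriction to $\ZZ_j$.

Let $\mathbf A$ be a piece of $\WW_0$. It is homeomorphic to a piece of a cover of $\XX$. Its non-empty intersections with the pieces of $\WW_1$ are disjoint clumps. There is at least one, since $\mathbf A$ surjects onto $\ZZ_0$. By Lemma \ref{lem:clump} there is exactly one.

An isomorphism over $\ZZ_1$ is a piece $\mathbf B$ of $\WW_1$ of degree $1$. Let $\mathbf B'$ be the union of $\mathbf B$ and all pieces of $\WW_0$ that meet it. By what we have just seen, the complement of $\mathbf B'$ is the union of the remaining pieces of $\WW_0$ and $\WW_1$. So $\mathbf B'$ is open, closed and invariant in $\WW$. It has degree $1$ over $\ZZ_1$, hence over $\ZZ$. It is the required extension.
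\end{proof}

\section{Modular curves and the congruence subgroup property}\label{sec:curves}

\subsection{The tower of curves}
Until Theorem \ref{thm:csp}, let $\Sigma=\{u,v\}$ be admissible with $v$ finite. We fix a principal congruence subgroup $H=\prod_xH_x\subseteq G(\bA^\Sigma)$ of non-trivial level. We take the level at one place $x_0$ so deep that $G(K)\cap H_{x_0}$ is torsion-free.

If $u$ is real, let $C=\mathbb C$ and let $\Omega$ be the upper half plane. Otherwise let $C$ be a completed algebraic closure of $K_u$ and let $\Omega$ be Drinfeld's half plane over $C$. In both cases $\Omega$ is connected. Let $\bar K$ be the algebraic closure of $K$ in $C$. If $\Delta_u(V)$ is torsion-free, then
\[
X(V)=\Delta_u(V)\backslash\Omega
\]
is a connected smooth projective curve. The group $G(\bA^u)$ acts on the tower of these curves. The tower consists of connected components of modular curves, as recalled below, and so it is defined over $\bar K$.

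The next proposition collects what we need from the reduction theory of modular curves. The letter $L$ runs through the compact open subgroups of $G(K_v)$.

\begin{prop}\label{prop:models}
For almost all $w$ the following holds. Let $R\subseteq\bar K$ be a valuation ring above $w$, with residue field $k$. There is an open subgroup $H'\subseteq H^w$ such that the curves $X(H'LP_{w,j})$, for $j\in\{0,e,1\}$, have flat projective models $\cX_j(L)$ over $R$ with these properties.
\begin{enumerate}
\item[(a)] For fixed $j$, the transition maps and the action of $G(K_v)$ extend to finite \'etale maps of the models. The projections extend to maps $\pi_j:\cX_e(L)\to\cX_j(L)$ for $j=0,1$.
\item[(b)] The models $\cX_0(L)$ and $\cX_1(L)$ are smooth.
\item[(c)] The special fibre of $\cX_e(L)$ is the union of two closed subsets $Z_0(L)$ and $Z_1(L)$, compatible with preimages under the transition maps. The map $\pi_j:Z_j(L)\to\cX_j(L)_k$ is a universal homeomorphism.
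\end{enumerate}
Moreover, let $Y\to X(HL)$ be a torsor under a finite group $Q$.
\begin{enumerate}
\item[(d)] For almost all $w$, the pullback of $Y$ extends to a torsor on $\cX_0(L)$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Number fields.} Let $B=D$ if $u$ is real. Otherwise let $B$ be obtained from $D$ by interchanging the invariants at $u$ and at a real place. The $X(V)$ are geometric connected components of the Shimura curves of $B$, compatibly with the Hecke action. For finite $u$ this is the theorem of \v Cerednik \cite{Ce,Va}, with maximal level at $u$. As usual, one shrinks the reduced norm of the level at auxiliary places to pass from $B^\times$ to the norm one group, see \cite[\S4]{Ca}.

For sufficiently small level away from $v$ and $w$, the models are those of Carayol \cite{Ca} and Jarvis \cite[\S10]{Ja}, and of \cite{Bu} for $K=\bQ$; see also \cite[Theorem 2.6]{MS}. They are \'etale in the level away from $w$, and smooth at maximal level. At Iwahori level the special fibre consists of two copies of the smooth special fibre, and each projection is an isomorphism on one copy. This gives (a), (b) and (c). Assertion (d) holds as soon as $\operatorname{char}(k)\nmid\#Q$, by Grothendieck's specialization theorem \cite[X \S3]{SGA1}.

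\smallskip
\emph{Function fields.} Let $K=\bF_q(\Gamma\!_K)$ for a smooth projective curve $\Gamma\!_K$, and let $\cD$ be a sheaf of maximal orders. We take $H'=H^w$. Let $M$ be the moduli scheme of $\cD$-elliptic sheaves with pole $u$ and a non-trivial level structure, taken up to shift. Away from $u$, the level and the ramified places, $M$ is a smooth projective curve over $\Gamma\!_K$, and the Hecke maps are finite \'etale \cite[\S\S4--7]{LRS}. By uniformization at $u$ \cite{BS,Sp}, the $X(V)$ are connected components of the curves $M_{\bar K}$, compatibly with the Hecke action. This gives the models $\cX_0(L)$. They all come from one scheme over an open part of $\Gamma\!_K$ when $L$ is fixed, so (d) follows by spreading out $Y$.

We describe Iwahori level directly. Over an $R$-scheme $S$, and away from $u$, a $\cD$-elliptic sheaf is a locally free $\cD\boxtimes\cO_S$-module $\cE$ of rank $1$ with a map $f:{}^\tau\cE\to\cE$ from its Frobenius pullback. After completion at $w$, Morita equivalence turns $f$ into a map of rank $2$ bundles. The condition on its cokernel then says that $\det(f)$ is an equation for the graph of $S\to\Gamma\!_K$.

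Let $M'\to M_R$ classify the $f$-stable submodules $\cE(-w)\subseteq\cE'\subseteq\cE$ that correspond to a line subbundle on $w\times S$. Passing from $\cE$ to $\cE'$ twists the determinant by $\cO(-w)$ and does not change the divisor of $\det(f)$. So $\cE'$ is again a $\cD$-elliptic sheaf, and
\[
\theta:(\cE,\cE')\mapsto(\cE',\cE(-w))
\]
is an endomorphism of $M'$. It is an automorphism, because $\theta^2$ is the twist by $\cO(-w)$. The generic fibre of $M'$ is the curve with Iwahori level, on which $\theta$ is the Hecke operator that reverses the chosen edge of $T_w$. We let $\pi_0$ be the forgetful map and $\pi_1=\pi_0\theta$. Both $M'$ and $\theta$ are compatible with the Hecke maps at $v$.

The scheme $w\times S$ consists of $\deg(w)$ copies of $S$, which Frobenius permutes cyclically. The graph meets just one of them, along the special fibre. On that copy $\cE$ gives a rank $2$ bundle $N$, and the $\deg(w)$-th iterate of $f$ gives a map $\beta:\Fr^*N\to N$, where $\Fr$ is the $q_w$-Frobenius. This map is bijective on the generic fibre and has rank $1$ on the special fibre. The choice of $\cE'$ amounts to the choice of a line subbundle $\ell\subseteq N$ with $\beta(\Fr^*\ell)\subseteq\ell$.

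Thus $M'\subseteq\mathbb P(N)$ is cut out by one equation of degree $q_w+1$. On the special fibre this equation factors into
\[
\ell=\im(\beta)\qquad\text{or}\qquad\Fr^*\ell=\ker(\beta).
\]
So $M'$ is finite and flat over $M_R$. Each of the two loci has exactly one geometric point in every fibre of $\pi_0$, so $\pi_0$ is a universal homeomorphism on it. Since $\theta$ permutes the irreducible components of the special fibre, the same holds for $\pi_1$. We let $\cX_e(L)$ be the preimage of $\cX_0(L)$ in $M'$, and $\cX_1(L)$ its image under $\pi_1$. This proves (a), (b) and (c).
\end{proof}

All special fibres are connected, by Zariski's connectedness theorem. For $j\in\{0,e,1\}$ we obtain a correspondence over $R$
\[
\XX_j=\big(\cX_j(P_{v,0})\leftarrow\cX_j(P_{v,e})\to\cX_j(P_{v,1})\big).
\]

\begin{lem}\label{lem:nocore}
The special fibre of $\XX_0$ has no core.
\end{lem}
\begin{proof}
The group $G(K_v)$ acts on the union $E$ of the function fields of the curves $\cX_0(L)_k$. A non-constant function $f$ common to the levels $P_{v,0}$ and $P_{v,1}$ is fixed by both groups, hence by $G(K_v)$. As $E/k(f)$ is algebraic, all orbits of $G(K_v)$ on $E$ are then finite, and so the action is trivial.

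But let $L$ be a proper open normal subgroup of $P_{v,0}$. Then $P_{v,0}/L$ is the group of deck transformations of the connected \'etale cover $\cX_0(L)\to\cX_0(P_{v,0})$. It acts freely on the special fibre, a contradiction.
\end{proof}

\subsection{Extension at almost all places}

\begin{prop}\label{prop:extend}
Every homomorphism $\ph$ from $\Delta_\Sigma(H)$ to a finite group $Q$ extends to $\Delta_{\Sigma\cup w}(H^w)$ for almost all $w$.
\end{prop}
\begin{proof}
\emph{Step 1: a torsor over $R$.} The quotients $\Delta_u(HP_{v,i})\backslash(\Omega\times Q)$, for $i\in\{0,e,1\}$, form a $Q$-torsor on the correspondence of the curves $X(HP_{v,i})$. It is algebraic by GAGA. It is defined over $\bar K$, because finite \'etale covers of a projective variety are insensitive to extensions of algebraically closed fields.

We choose $w$ such that Proposition \ref{prop:models} applies, including (d) for the three terms of this torsor. As the models are normal, the maps between the terms extend too. We obtain a torsor $\YY$ on $\XX_0$.

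\emph{Step 2: the special fibre.} Let $\ZZ=\ZZ_0\cup\ZZ_1$ be the special fibre of $\XX_e$. Since $\pi_1$ is a universal homeomorphism on $\ZZ_1$, there is a torsor $\YY'$ on the special fibre of $\XX_1$ with an isomorphism
\[
\pi_0^*\YY|_{\ZZ_1}\simeq\pi_1^*\YY'|_{\ZZ_1}.
\]
By Lemma \ref{lem:nocore} and Proposition \ref{prop:lefschetz}, this isomorphism extends to $\ZZ$.

\emph{Step 3: lifting.} The ring $R$ is henselian. For a proper $R$-scheme, restriction to the special fibre is an equivalence on finite \'etale covers \cite[Tag 0A48]{St}. We apply this to all terms. It shows that $\YY'$ lifts to $\XX_1$ and that the isomorphism lifts to an isomorphism
\[
\alpha:\pi_0^*\YY\simeq\pi_1^*\YY'\qquad\text{on }\XX_e.
\]

\emph{Step 4: back to groups.} Set $\Delta_{ij}=\Delta_u(H'P_{v,i}P_{w,j})$. Over $C$, the nine curves are the quotients $\Delta_{ij}\backslash\Omega$. By means of $\alpha$, the pullbacks to $\Omega$ of the three terms of $\YY'$ are compatibly identified with $\Omega\times Q$. The group $\Delta_{i1}$ acts on the $i$-th pullback. Since $\Omega$ is connected, it acts by
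\[
\gamma(z,g)=(\gamma z,\psi_i(\gamma)g)
\]
for a homomorphism $\psi_i:\Delta_{i1}\to Q$.

Both $\psi_0$ and $\psi_1$ restrict to $\psi_e$, because $\YY'$ is a torsor on the correspondence. By \eqref{eq:amalgam} at $v$, they define a homomorphism $\psi:\Delta_\Sigma(H'P_{w,1})\to Q$. As $\alpha$ is defined on $\XX_e$, we have $\psi_i=\ph$ on $\Delta_{ie}$. These groups generate $\Delta_\Sigma(H'P_{w,e})$, so $\psi=\ph$ there. By \eqref{eq:amalgam} at $w$, the maps $\ph$ and $\psi$ define a homomorphism on $\Delta_{\Sigma\cup w}(H')$. Lemma \ref{lem:ext}(2) completes the proof.
\end{proof}

\begin{thm}\label{thm:csp}
Let $\Sigma$ be admissible with $\#\Sigma\ge2$. Then every subgroup of finite index in $\Delta_\Sigma(U)$ is a congruence subgroup. Equivalently, the profinite completion of $\Delta_\Sigma(U)$ is $U$.
\end{thm}
\begin{proof}
For $\#\Sigma=2$ we may shrink $U$ to a group $H$ as above. The claim then follows from Propositions \ref{prop:extend} and \ref{prop:criterion}.

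In general, choose an admissible pair $\{u,v\}\subseteq\Sigma$, and let $N\subseteq\Delta_\Sigma(U)$ have finite index. By the first case, $N$ contains $\Delta_{\{u,v\}}(U'W)$ for some open $U'\subseteq U$ and some compact open $W$ at the remaining places of $\Sigma$. Lemma \ref{lem:ext}(1) gives
\[
\Delta_\Sigma(U')=\big(N\cap\Delta_\Sigma(U')\big)\,\Delta_{\{u,v\}}(U'W)\subseteq N.\qedhere
\]
\end{proof}

\begin{rmk}
Let $u$ be real and let $\ell$ be any prime. By \eqref{eq:amalgam} and Theorem \ref{thm:csp}, the kernel of
\[
H^1(X(HP_{v,0}),\bF_\ell)\oplus H^1(X(HP_{v,1}),\bF_\ell)\to H^1(X(HP_{v,e}),\bF_\ell)
\]
is the group of continuous characters $H\to\bF_\ell$. This is Ihara's lemma for Shimura curves with constant coefficients. Compare \cite{DT,MS}, which impose conditions on $\ell$ or on a residual Galois representation.
\end{rmk}

\section{Ramanujan complexes}\label{sec:ram}

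From now on $D$ ramifies at all archimedean places. We set $d=\#\Sigma$ and $\PT_\Sigma=\prod_{v\in\Sigma}T_v$. For a torsion-free cocompact lattice $\Gamma\subseteq\prod_{v\in\Sigma}\PGL_2(K_v)$ we set $X_\Gamma=\Gamma\backslash\PT_\Sigma$.

Following \cite{JL,RSV}, we call $X_\Gamma$ a \textbf{cubical Ramanujan complex} if, for each $v\in\Sigma$, every eigenvalue of the adjacency operator in direction $v$ is $\pm(q_v+1)$ or has absolute value at most $2\sqrt{q_v}$. We use the following known consequence of the Jacquet--Langlands correspondence and the Ramanujan--Petersson conjecture. The latter is a theorem of Drinfeld \cite{Dr} for function fields, and is proved in \cite{Bl} for Hilbert modular forms. See \cite{JL,LSV} for the deduction.

\begin{thm}\label{thm:graph}
If $v$ is a split place and $\Delta_v(V)$ is torsion-free, then $\Delta_v(V)\backslash T_v$ is a connected bipartite Ramanujan graph.
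\end{thm}

\begin{thm}\label{thm:ram}
Let $d\ge2$, and let $\Gamma\subseteq\prod_{v\in\Sigma}\PGL_2(K_v)$ be torsion-free and commensurable with the image of a congruence subgroup. Then $X_\Gamma$ is a cubical Ramanujan complex.
\end{thm}
\begin{proof}
By Theorem \ref{thm:csp}, $\Gamma$ contains the image of a torsion-free $\Delta=\Delta_\Sigma(U)$ with finite index. Eigenfunctions pull back along $X_\Delta\to X_\Gamma$, so it suffices to treat $X_\Delta$. By strong approximation, its edges in direction $v$ form the disjoint union of the graphs
\[
\Delta_v\Big(U\prod_{x\in\Sigma\setminus v}P_{x,i_x}\Big)\backslash T_v,\qquad i_x\in\{0,1\}.
\]
These are Ramanujan by Theorem \ref{thm:graph}.
\end{proof}

This applies to all quaternionic lattices of \cite[\S\S2--3]{RSV}, whose set $S_0$ is our $\Sigma$. For $d=1$ the group $\Gamma$ is free. Its cyclic covers of large degree have eigenvalues close to $q_v+1$, so the hypothesis $d\geq2$ is necessary.

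\section{Coboundary expansion}\label{sec:cob}

\subsection{Small cochains}
Let $X$ be a finite cube complex and $A$ an abelian group. For $f\in C^k(X,A)$, let $\|f\|$ be the number of cells in the support of $f$, divided by the number of vertices of $X$. This norm is preserved by pullback along covers of constant degree. For our complexes it differs from the usual normalizations by bounded factors.

\begin{defi}
A family of $n$-dimensional complexes is a family of \textbf{coboundary expanders} over $A$ if there is $c>0$ such that
\[
\|\delta f\|\ge c\cdot\dist(f,B^k)\qquad\text{for all }0\le k<n\text{ and all }f\in C^k(X,A).
\]
Here $B^k$ is the group of coboundaries, and $B^0$ consists of the constants. When $A$ is not mentioned, we mean $A=\bF_2$.
\end{defi}

A complex with $H^k(X,A)\neq0$ for some $0<k<n$ satisfies this inequality for no $c>0$.

For non-empty $J\subseteq\Sigma$, a \textbf{$J$-complex} is a quotient $\Delta_J(V)\backslash\PT_J$ with $\Delta_J(V)$ torsion-free. We orient the edges of each tree from type $0$ to type $1$, which orients all cells. We set $C^{-1}=0$.

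\begin{thm}\label{thm:small}
There is $\eta>0$, depending only on $K$, $D$ and $J$, with the following property. Let $X$ be a $J$-complex, let $A$ be an abelian group and let $k<\#J$. For every $f\in C^k(X,A)$ with $\|f\|\le\eta$ there is $y\in C^{k-1}(X,A)$ with
\[
\|y\|\le\eta^{-1}\|f\|\qquad\text{and}\qquad\|f-\delta y\|\le\eta^{-1}\|\delta f\|.
\]
\end{thm}

We first translate this into the vanishing of an asymptotic cohomology group, a device borrowed from stability theory \cite{DGLT}. Fix positive numbers $\ep_n\to0$ and abelian groups $A_n$. For a sequence $Y=(Y_n)$ of cube complexes of bounded degree, set
\[
\cC^k(Y)=\{(f_n)\ ;\ f_n\in C^k(Y_n,A_n),\ \|f_n\|=O(\ep_n)\}\big/\{(f_n)\ ;\ \|f_n\|=o(\ep_n)\}.
\]
Let $\cH^k(Y)$ be the cohomology of this complex. We usually drop the index $n$.

\begin{lem}\label{lem:asym}
\begin{enumerate}
\item Assume Theorem \ref{thm:small} for $J$. Let $Y_n$ be a disjoint union of $J$-complexes, each containing at least a proportion $\kappa_n$ of the vertices, where $\ep_n/\kappa_n\to0$. Then $\cH^k(Y)=0$ for $k<\#J$.
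\item Assume that $\cH^k(Y)=0$ for $k<\#J$, for all sequences $Y$ of $J$-complexes and all $\ep_n$ and $A_n$. Then Theorem \ref{thm:small} holds for $J$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We apply the theorem on each component and add up the sizes of the supports.

(2) Fix $k$. There is $\eta>0$ such that, whenever $0<\|f\|\le\eta$ and $\|\delta f\|\le\eta\|f\|$, some $y$ satisfies
\[
\|y\|\le\eta^{-1}\|f\|\qquad\text{and}\qquad\|f-\delta y\|\le\|f\|/2.
\]
Indeed, counterexamples $f_n$ for $\eta=1/n$ would give a non-zero class in $\cH^k$, with $\ep_n=\|f_n\|$.

Given $f$ with $\|f\|\le\eta$, we replace it by $f-\delta y$ for as long as this statement applies. This does not change $\delta f$. The process ends with a cochain of norm at most $\eta^{-1}\|\delta f\|$, and the sum of the cochains $y$ has norm at most $2\eta^{-1}\|f\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
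For $\#J=1$ the claim is the edge expansion of the graphs in Theorem \ref{thm:graph}. We assume the theorem for $J$, with $m=\#J$, and prove it for $J\cup v$ by means of Lemma \ref{lem:asym}(2).

The complex $X=\Delta_{J\cup v}(V)\backslash\PT_{J\cup v}$ is the double mapping cylinder of the covers
\[
Y_0\leftarrow Y_e\to Y_1,\qquad Y_i=\Delta_J(VP_{v,i})\backslash\PT_J.
\]
For a sequence of such complexes we get an exact sequence
\[
\cH^{k-1}(Y_e)\to\cH^k(X)\to\cH^k(Y_0)\oplus\cH^k(Y_1)\to\cH^k(Y_e).
\]
By induction it suffices to show that the last map is injective for $k=m$. So let $a_0$ and $a_1$ be $m$-cochains of norm $O(\ep)$ on $Y_0$ and $Y_1$ whose pullbacks to $Y_e$ satisfy
\begin{equation}\label{eq:step}
a_0-a_1=\delta b+r,\qquad\|b\|=O(\ep),\quad\|r\|=o(\ep).
\end{equation}
By symmetry it is enough to show that $a_0$ vanishes in $\cH^m(Y_0)$.

\emph{Step 1: long walks.} Choose even integers $N\to\infty$ so slowly that
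\[
N\|r\|=o(\ep)\qquad\text{and}\qquad N(q_v+1)^{(m+1)N}\ep\to0.
\]
Let $Y'=Y_e\times_{Y_1}Y_e\times_{Y_0}\dots\times_{Y_1}Y_e$, with $N$ factors. Its cells are the walks of length $N$ in direction $v$ that start at a cell of $Y_0$. Source and target define covers $s,t:Y'\to Y_0$ of degree $(q_v+1)^N$.

Let $Y^{[i]}$ be the $i$-th fibre power of $s$, with $Y^{[0]}=Y_0$. Its components belong to pointwise stabilizers of finite subtrees of $T_v$, so they are $J$-complexes. By Lemma \ref{lem:asym}(1),
\begin{equation}\label{eq:columns}
\cH^k(Y^{[i]})=0\qquad\text{for }k<m\text{ and }i\le m+1.
\end{equation}
Summing \eqref{eq:step} along the walk, with alternating signs, gives
\[
s^*a_0-t^*a_0=\delta b'+r',\qquad\|b'\|=O(N\ep),\quad\|r'\|=o(\ep).
\]
The norm of $b'$ on each component of $Y'$ tends to $0$. So the theorem for $J$ allows us to change $b'$ by a coboundary and achieve $\|b'\|=O(\|\delta b'\|)=O(\ep)$.

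\emph{Step 2: separating source and target.} Join each $m$-cell of $Y_0$ to its faces of dimension $m-1$. This gives a bipartite graph whose valencies are bounded by a constant $c\geq 2$. Let $\rho$ be the distance in this graph to the support of $a_0$. It is even on $m$-cells and odd on $(m-1)$-cells.

Set $\lambda=2\sqrt{q_v}/(q_v+1)<1$, and choose integers $M\to\infty$ so slowly that $c^{2M}(\ep+\lambda^N)\to0$. For some odd $h<2M$, the restriction of $b'$ to the cells with $\rho\circ s=h$ has norm at most $\|b'\|/M=o(\ep)$. Let $b''$ be the restriction of $b'$ to the cells with $\rho\circ s\le h$.

Then $\delta b''=\delta b'$ where $\rho\circ s<h$, and $\delta b''=0$ where $\rho\circ s>h+1$. Where $\rho\circ s=h+1$, the cochain $\delta b''$ has norm $o(\ep)$. Therefore
\[
s^*a_0-\delta b''=\mathbf 1_{\{\rho\circ s<h\}}\cdot t^*a_0+o(\ep).
\]
The $m$-cells of $Y_0$ and $Y_1$ are the vertices of the connected bipartite Ramanujan graph $\Delta_v(V\prod_{x\in J}P_{x,e})\backslash T_v$. Among the $m$-cells of $Y_0$, those with $\rho<h$ have proportion $O(c^{2M}\ep)$, and those in the support of $a_0$ have proportion $O(\ep)$. By the expander mixing lemma, the walks of length $N$ from the first set to the second have proportion
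\[
O\big(c^{2M}(\ep^2+\lambda^N\ep)\big)=o(\ep).
\]
Hence $s^*a_0=\delta b''$ in $\cC^m(Y')$.

\emph{Step 3: descent.} For each $k$ the \v Cech complex
\[
0\to\cC^k(Y^{[0]})\xrightarrow{\ \partial\ }\cC^k(Y^{[1]})\xrightarrow{\ \partial\ }\cC^k(Y^{[2]})\to\cdots
\]
is exact. Indeed, choosing one cell of $Y'$ above each $k$-cell of $Y_0$ defines a contraction $\sigma$ of the ordinary \v Cech complex. For uniformly random choices, the expectation of $\|\sigma f\|$ is $\|f\|$. So for given $f$ some choice has both $\|\sigma f\|\le3\|f\|$ and $\|\sigma\partial f\|\le3\|\partial f\|$. Now use $f=\partial\sigma f+\sigma\partial f$.

Start with $y_1=b''$. By \eqref{eq:columns} we find successively $y_i\in\cC^{m-i}(Y^{[i]})$ for $i\le m$ with $\partial y_i=\delta y_{i+1}$ and $\partial y_m=0$. Write $y_m=\partial z$. Replacing $y_{m-1}$ by $y_{m-1}-\delta z$ makes $\partial y_{m-1}=0$. Continuing downwards, we change $y_1$ by a coboundary so that $y_1=s^*y$. Then $s^*(a_0-\delta y)=0$, and so $a_0=\delta y$ in $\cC^m(Y_0)$.
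\end{proof}

\begin{cor}\label{cor:cos}
There is $c>0$ such that the following holds for all $\Sigma$-complexes $X$ and all abelian groups $A$.
\begin{enumerate}
\item A cocycle of degree $k<d$ that is not a coboundary has norm at least $c$.
\item For $k\le d-2$, every $f\in C^k(X,A)$ satisfies $\|\delta f\|\ge c\cdot\dist(f,Z^k)$, where $Z^k$ is the group of cocycles.
\end{enumerate}
\end{cor}
\begin{proof}
(1) is Theorem \ref{thm:small} for cocycles. In (2) we may assume $\|\delta f\|\le\eta$, since all norms are bounded. The theorem, applied to $\delta f$, gives $y$ with $\delta y=\delta f$ and $\|y\|\le\eta^{-1}\|\delta f\|$. Then $f-y$ is a cocycle.
\end{proof}

\subsection{The lattices over $\bF_q(t)$}
Let $q$ be a power of an odd prime $p$. We recall the setting of \cite[\S2]{RSV}. The algebra $D$ over $K=\bF_q(t)$ ramifies exactly at $0$ and $\infty$, the set $\Sigma\subseteq\bF_q^\times$ consists of rational places, and $S=\Sigma\cup\{0,\infty\}$. Let $\fm_0$ and $\fm_\infty$ be the maximal ideals of the maximal orders at the ramified places.

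The torsion-free lattice $\Gamma_S\subseteq D^\times/K^\times$ has a symmetric generating set represented by elements of $1+\fm_0$. These are integral outside $\infty$ and have reduced norm $1-t/\tau$ with $\tau\in\Sigma$. Among the $S$-integral elements of $D^\times/K^\times$, the group $\Gamma_S$ is the kernel of the conjugation action on $\fm_0/\fm_0^2$ \cite[Corollary 2.22]{RSV}. The congruence subgroups of \cite[Remark 6.10]{RSV} are those whose level is prime to $S$.

Let $U(a,b)$ be the group of integral elements of $G(\bA^\Sigma)$ that are congruent to $1$ modulo $\fm_0^a$ and $\fm_\infty^b$. Let $\Gamma_S^+$ be the kernel of the type homomorphism $\Gamma_S\to\{\pm1\}^\Sigma$.

\begin{lem}\label{lem:plus}
The group $\Delta_\Sigma(U(1,0))$ maps isomorphically onto $\Gamma_S^+$.
\end{lem}
\begin{proof}
Its elements preserve types and act trivially on $\fm_0/\fm_0^2$, and it does not contain $-1$. So it embeds into $\Gamma_S^+$. Conversely, a type preserving word in the generators has reduced norm $g^2$, where $g$ is a product of factors $1-t/\tau$. Dividing the word by $g$ gives an element of $\Delta_\Sigma(U(1,0))$.
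\end{proof}

For $n\ge1$ we set $\Gamma(n)=\Delta_\Sigma(U(n,1))$. These are normal subgroups of $\Gamma_S$ of unbounded index. The $1$-skeleton of $X_{\Gamma(n)}$ is the Cayley graph of $\Gamma_S/\Gamma(n)$, of valency $d(q+1)$.

\begin{thm}\label{thm:cob}
Let $d\ge2$, and let $\Gamma\subseteq\Gamma_S$ have finite index.
\begin{enumerate}
\item If $\Gamma\not\subseteq\Gamma_S^+$, or if $\Gamma$ contains a principal congruence subgroup of level prime to $S$, then $H^1(X_\Gamma,\bF_2)\ne0$.
\item If $d\ge3$ and $\Gamma\subseteq\Gamma_S^+$, then $H^2(X_\Gamma,\bF_2)\ne0$.
\item Let $A$ be a finite abelian group of order prime to $p$. Then $H^1(X_{\Gamma(n)},A)=0$. If $d\ge3$, the $2$-skeleta of the $X_{\Gamma(n)}$ are coboundary expanders over $A$, with a constant independent of $n$ and $A$.
\end{enumerate}
\end{thm}
\begin{proof}
The cohomology of $X_\Gamma$ is that of $\Gamma$.

(1) If $\Gamma\not\subseteq\Gamma_S^+$, some coordinate of the type homomorphism is a non-trivial class. Otherwise $\Gamma\subseteq G(K)$ by Lemma \ref{lem:plus}. As the level avoids $\infty$, strong approximation shows that $\Gamma$ is dense in $G(K_\infty)$. Reduction modulo $\fm_\infty$ maps $G(K_\infty)$ onto the norm one subgroup of $\bF_{q^2}^\times$. This group is cyclic of even order $q+1$.

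(2) By Theorem \ref{thm:csp} we have $\Gamma=\Delta_\Sigma(U)$ for some $U$. Choose $v\in\Sigma$ and set $\Gamma_i=\Delta_{\Sigma\setminus v}(UP_{v,i})$. The amalgam \eqref{eq:amalgam} gives an exact sequence
\[
H^1(\Gamma_0,\bF_2)\oplus H^1(\Gamma_1,\bF_2)\to H^1(\Gamma_e,\bF_2)\to H^2(\Gamma,\bF_2).
\]
Since $d-1\ge2$, Theorem \ref{thm:csp} identifies $H^1(\Gamma_i,\bF_2)$ with the continuous characters of $U\times P_{v,i}$. For $i=0,1$ the group $P_{v,i}\simeq\SL_2(\cO_v)$ is generated by pro-$p$ subgroups, so these characters factor through $U$. But the Iwahori group $P_{v,e}$ maps onto $\bF_q^\times$, and so has a character of order $2$. Hence the first map is not surjective.

(3) Each factor of $U(n,1)$ is a pro-$p$ group or a group $\SL_2(\cO_x)$. So $U(n,1)$ is topologically generated by pro-$p$ subgroups, and Theorem \ref{thm:csp} gives $\Hom(\Gamma(n),A)=0$. Thus $Z^k=B^k$ for $k=0,1$. For $d\ge3$, Corollary \ref{cor:cos}(2) is the required inequality in these degrees.
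\end{proof}

\begin{rmk}\label{rmk:open}
For $d=2$ the square complexes $X_{\Gamma(n)}$ have expanding $1$-skeleta and no $H^1$ with coefficients $\bF_2$. By Theorem \ref{thm:small}, they satisfy the coboundary inequality for all $1$-cochains within distance $\eta$ of a coboundary. We have not proved it for the remaining cochains. This is the only case in which allowing level at the ramified places could still save \cite[Conjecture 6.13]{RSV}.
\end{rmk}

\begin{thebibliography}{DGLT}
\bibitem[BLN]{BLN} M. Bafna, A. Li, Q. T. Nguyen, \emph{Good quantum locally testable codes from product expansion}, arXiv:2609.26735.
\bibitem[Bl]{Bl} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in: Noncommutative geometry and number theory, Vieweg, 2006.
\bibitem[BS]{BS} A. Blum, U. Stuhler, \emph{Drinfeld modules and elliptic sheaves}, in: Lecture Notes in Math. 1649, Springer, 1997.
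\bibitem[BM]{BM} M. Burger, S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000).
\bibitem[Bu]{Bu} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. 87 (1997).
\bibitem[Ca]{Ca} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).
\bibitem[Ce]{Ce} I. V. \v Cerednik, \emph{Uniformization of algebraic curves by discrete arithmetic subgroups of $\PGL_2(k_w)$ with compact quotient spaces}, Mat. Sb. 100 (1976).
\bibitem[CL]{CL} M. Chapman, A. Lubotzky, \emph{Stability of homomorphisms, coverings and cocycles II}, arXiv:2311.06706.
\bibitem[DGLT]{DGLT} M. De Chiffre, L. Glebsky, A. Lubotzky, A. Thom, \emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum Math. Sigma 8 (2020).
\bibitem[DT]{DT} F. Diamond, R. Taylor, \emph{Non-optimal levels of mod $l$ modular representations}, Invent. Math. 115 (1994).
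\bibitem[DLV]{DLV} I. Dinur, T.-C. Lin, T. Vidick, \emph{Expansion of high-dimensional cubical complexes with application to quantum locally testable codes}, FOCS 2024.
\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{The proof of Petersson's conjecture for $\mathrm{GL}(2)$ over a global field of characteristic $p$}, Funct. Anal. Appl. 22 (1988).
\bibitem[EK]{EK} S. Evra, T. Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, STOC 2016.
\bibitem[GJ]{GJ} W. Gay, F. Granha Jeronimo, \emph{Asymptotically good quantum locally testable codes}, arXiv:2609.20780.
\bibitem[HP]{HP} E. Hallouin, M. Perret, \emph{Recursive towers of curves over finite fields using graph theory}, Mosc. Math. J. 14 (2014).
\bibitem[Ih]{Ih} Y. Ihara, \emph{Congruence relations and fundamental groups}, J. Algebra 75 (1982).
\bibitem[Ja]{Ja} F. Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compositio Math. 116 (1999).
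\bibitem[JL]{JL} B. Jordan, R. Livn\'e, \emph{The Ramanujan property for regular cubical complexes}, Duke Math. J. 105 (2000).
\bibitem[KKL]{KKL} T. Kaufman, D. Kazhdan, A. Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, arXiv:1409.1397.
\bibitem[Kr]{Kr} R. Krishnamoorthy, \emph{Correspondences without a core}, Algebra Number Theory 12 (2018).
\bibitem[LRS]{LRS} G. Laumon, M. Rapoport, U. Stuhler, \emph{$\cD$-elliptic sheaves and the Langlands correspondence}, Invent. Math. 113 (1993).
\bibitem[LSV]{LSV} A. Lubotzky, B. Samuels, U. Vishne, \emph{Ramanujan complexes of type $\tilde A_d$}, Israel J. Math. 149 (2005).
\bibitem[MS]{MS} J. Manning, J. Shotton, \emph{Ihara's lemma for Shimura curves over totally real fields via patching}, arXiv:1907.06043.
\bibitem[OAI]{OAI} OpenAI, \emph{Bounded-degree coboundary expanders in every dimension}, preprint, September 2026, github.com/openai/math.
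\bibitem[PR]{PR} G. Prasad, A. S. Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. 292 (2016), arXiv:1503.03713.
\bibitem[RR]{RR} M. M. Radhika, M. S. Raghunathan, \emph{On the congruence subgroup problem for anisotropic groups of inner type $A_n$}, Math. Z. 295 (2020).
\bibitem[Ra]{Ra} A. S. Rapinchuk, \emph{The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density}, arXiv:2603.27472.
\bibitem[RSS]{RSS} A. S. Rapinchuk, Y. Segev, G. M. Seitz, \emph{Finite quotients of the multiplicative group of a finite dimensional division algebra are solvable}, J. Amer. Math. Soc. 15 (2002).
\bibitem[RSV]{RSV} N. Rungtanapirom, J. Stix, A. Vdovina, \emph{Infinite series of quaternionic $1$-vertex cube complexes, the doubling construction, and explicit cubical Ramanujan complexes}, arXiv version of August 2018.
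\bibitem[Se]{Se} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970).
\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.
\bibitem[Sp]{Sp} M. Spie{\ss}, \emph{Twists of Drinfeld--Stuhler modular varieties}, arXiv:math/0701566.
\bibitem[St]{St} \emph{The Stacks Project}, stacks.math.columbia.edu.
\bibitem[Va]{Va} Y. Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. 49 (1998).
\end{thebibliography}
\end{document}
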